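\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\al{\alpha}\def\be{\beta}\def\ga{\gamma}\def\de{\delta}\def\ep{\epsilon}
\def\ka{\kappa}\def\rh{\rho}\def\om{\omega}\def\De{\Delta}\def\Ga{\Gamma}
\def\N{\mathbb{N}}\def\R{\mathbb{R}}\def\p{\partial}
\def\cF{\mathcal{F}}\def\cP{\mathcal{P}}\def\cQ{\mathcal{Q}}
\def\cB{\mathcal{B}}\def\cC{\mathcal{C}}\def\cD{\mathcal{D}}\def\cJ{\mathcal{J}}
\def\fm{\mathfrak{m}}\def\fa{\mathfrak{a}}

\title[Whitney's extension problem for $C^\infty$]
{Smooth selections for affine-set valued maps and Whitney's extension problem for $C^\infty$}
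\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A function on a subset of $\R^n$, $n\ge2$, may have $C^m$-extensions for all finite $m$ and no $C^\infty$-extension. We characterize the functions that have a $C^\infty$-extension. To the function we attach a map whose values are affine spaces of formal power series, and we refine this map by testing for Lipschitz selections on finite sets. A smooth extension exists if and only if no value is empty after $\om^{n-1}$ refinements, where $\om$ is the first infinite ordinal. This ordinal is optimal for every $n\ge 2$. It is also intrinsic: the trace of $C^\infty(\R^n)$ on a compact set is always of Borel class $\mathbf\Pi^0_{\om^{n-1}}$, and in general of no lower class. We also obtain a criterion for the smooth solvability of linear systems with arbitrary coefficients.
\end{abstract}

\keywords{Whitney's extension problem, Lipschitz selections, Glaeser refinement, Hilbert--Samuel function, Borel hierarchy}
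\subjclass[2020]{26E10, 26E25, 58C25, 13D40, 03E15}

\maketitle

\section{Introduction}

We solve the $C^\infty$-case of Whitney's extension problem:
\emph{Given a set $X\subse\R^n$ and a function $f:X\to\R$, how can one decide whether $f$ extends to a $C^\infty$-function on $\R^n$?}

For $C^m$ with finite $m$, the answer was found by Whitney \cite{W34} if $n=1$, by Glaeser \cite{G58} if $m=1$, and by Fefferman \cite{F06} in general, after work of Bierstone, Milman, and Paw{\l}ucki \cite{BMP03}. On closed subsets of the line, a function with $C^m$-extensions for all $m$ has a $C^\infty$-extension, by Merrien \cite{Me66}. The same holds on semicoherent subanalytic sets \cite{BMP96,BM98}. Paw{\l}ucki \cite{P98} showed that it fails in the plane, so the criteria of finite order do not decide the question. To our knowledge, no criterion for arbitrary sets was known in any dimension $n\ge2$.

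Our setting resembles that of Parusi\'nski and Rainer's work \cite{PR} on definable extensions. Following Brudnyi and Shvartsman \cite{BS01}, they translate an extension problem into a Lipschitz selection problem for an affine-set valued map, and solve the latter by induction on the dimension of the values. For $C^\infty$, the values are spaces of formal power series, usually of infinite dimension and infinite codimension. We use an induction on an ordinal-valued codimension.

\subsection{Main results}
Let $\cF_x=\R[[z-x]]$ be the ring of formal power series at $x\in\R^n$, and let $\pi^m:\cF_x\to\cP_m$ be the truncation onto the polynomials of degree at most $m$. A \emph{bundle} is a map $H$ which assigns to each $x\in\R^n$ a set $H(x)\subseteq\cF_x$ that is empty or a coset of an ideal (possibly the unit ideal). A \emph{smooth selection} of $H$ is a function $F\in C^\infty(\R^n)$ whose Taylor series $T_xF$ lies in $H(x)$ for all $x$. The smooth extensions of $f:X\to\R$ are the smooth selections of
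\[
H_f(x):=\begin{cases}\{P\in\cF_x:P(x)=f(x)\}&\text{if }x\in X,\\ \cF_x&\text{otherwise.}\end{cases}
\]

For a finite set $S$ and polynomials $p_y\in\cP_m$, $y\in S$, consider the Lipschitz norm
\[
\|(p_y)\|_m:=\max_{y,\,|\mu|\le m}|\p^\mu p_y(y)|+\max_{y\ne y',\,|\mu|\le m}\frac{|\p^\mu(p_y-p_{y'})(y)|}{\|y-y'\|^{m+1-|\mu|}}.
\]
Let $k(m,n)$ be the integer in Fefferman's finiteness principle, Theorem~\ref{thm:Feff}. The \emph{refinement} $H'$ of $H$ is defined as follows. A series $P\in H(x)$ belongs to $H'(x)$ if for every $m$ there are $C,\de>0$ such that, for every set $S$ of at most $k(m,n)$ points within distance $\de$ of $x$, there exist
\[
P_y\in H(y),\quad y\in S\cup\{x\},\qquad\text{with}\qquad P_x=P\quad\text{and}\quad\|(\pi^mP_y)\|_m\le C.
\]
We iterate along the ordinals: $H^0:=H$, $H^{\al+1}:=(H^\al)'$, and $H^\al(x):=\bigcap_{\be<\al}H^\be(x)$ if $\al$ is a limit. Throughout, $\om$ is the first infinite ordinal.

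\begin{maintheorem}\label{thm:A}
Let $n\ge2$, $X\subseteq\R^n$, and $f:X\to\R$. The following are equivalent.
\begin{enumerate}
\item $f$ extends to a $C^\infty$-function on $\R^n$.
\item $H_f^{\om^{n-1}}$ has no empty value.
\end{enumerate}
The ordinal $\om^{n-1}$ is optimal. There is a countable compact set $X\subseteq\R^n$ such that, for each $\al<\om^{n-1}$, some continuous $f:X\to\R$ has no $C^\infty$-extension although $H_f^\al$ has no empty value.
\end{maintheorem}

In the plane, (2) says that none of $H_f',H_f'',H_f''',\ldots$ has an empty value (Lemma~\ref{lem:compact}), and no fixed finite number of these tests suffices. The first test is equivalent to $C^m$-extendability for all $m$ (Remark~\ref{rem:first}). Thus Paw{\l}ucki's example corresponds to $\al=1$, and Merrien's theorem to the ordinal $\om^0=1$.

The equivalence in Theorem~\ref{thm:A} is a special case of a selection theorem.

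\begin{maintheorem}\label{thm:B}
For a bundle $H$ on $\R^n$, $n\ge2$, the following are equivalent.
\begin{enumerate}
\item $H$ has a smooth selection.
\item $H^{\om^{n-1}}$ has no empty value.
\end{enumerate}
In that case, $H^{\om^{n-1}}(x)$ is precisely the set of Taylor series at $x$ of the smooth selections of $H$.
\end{maintheorem}

The method also solves the $C^\infty$-version of the Brenner--Epstein--Hochster--Koll\'ar problem, whose $C^m$-version is due to Fefferman and Luli \cite{FL14}. Consider
\begin{equation}\label{eq:system}
\sum_{j=1}^MA_{ij}(x)F_j(x)=b_i(x),\qquad x\in X,\ i=1,\ldots,N,
\end{equation}
where $A_{ij},b_i$ are arbitrary functions on $X\subseteq\R^n$, $n\ge1$. As in \cite{FL14}, we add variables $\xi\in\R^M$. Let $H(x,0)$ consist of the series $P$ in the ideal $(\xi_1,\ldots,\xi_M)$ which, if $x\in X$, satisfy $\sum_jA_{ij}(x)\p_{\xi_j}P(x,0)=b_i(x)$ for all $i$. For $\xi\ne0$ put $H(x,\xi):=\cF_{(x,\xi)}$.

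\begin{maintheorem}\label{thm:C}
The system \eqref{eq:system} has a solution $F\in C^\infty(\R^n,\R^M)$ if and only if $H^{\om^n}$ has no empty value.
\end{maintheorem}

One might hope that a different criterion could avoid transfinite iteration. The next result measures the complexity of the problem without reference to any method.

\begin{maintheorem}\label{thm:D}
Let $n\ge2$. For every compact $X\subseteq\R^n$, the trace space $C^\infty(\R^n)|_X$ is a $\mathbf\Pi^0_{\om^{n-1}}$-subset of the Banach space $C(X)$. For some countable compact $X$, it is not a $\mathbf\Pi^0_\al$-subset for any $\al<\om^{n-1}$.
\end{maintheorem}

In particular, already in the plane, smooth extendability cannot be expressed by applying finitely many quantifiers over the integers to open or closed conditions on $f$.

We prove Theorems~\ref{thm:B} and~\ref{thm:C} in Section~\ref{sec:selection}. A bundle without empty values that equals its refinement has a smooth selection; this follows from theorems of Fefferman and Whitney by the Mittag-Leffler procedure. The main point is to bound the number of refinements. We extend Glaeser's stabilization argument (see \cite{G58,BMP03,F06}, and \cite{KZ07} for the number of steps in the $C^1$-case), with the Hilbert--Samuel polynomial in place of the dimension. Its semicontinuity is central in \cite{BM98}, and the associated ordinals are studied in \cite{AP04}. The sharp exponent $n-1$ comes from Proposition~\ref{prop:key}, which shows that the constant term of this polynomial can be ignored. Section~\ref{sec:extension} contains the examples and the proofs of Theorems~\ref{thm:A} and~\ref{thm:D}.

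\subsection*{Notation}
We write $\N=\{0,1,\ldots\}$, $\|\cdot\|$ for the maximum norm, and $Q(x,r)$ for the closed cube with center $x$ and radius $r$; also $Q(r):=Q(0,r)$. The Taylor polynomial of order $m$ of $F$ at $x$ is $J^m_xF$, and $\|F\|_{C^m}:=\max_{|\mu|\le m}\sup|\p^\mu F|$. If $\rh=\lambda+j$, where $\lambda$ is zero or a limit ordinal and $j\in\N$, then $2\rh:=\lambda+2j$. Thus $\rh'<\rh$ implies $2\rh'+2\le2\rh$.

\section{Preliminaries}

Here we collect the known results that we use.

\subsection{Formal power series}
Let $\fm_x$ be the maximal ideal of $\cF_x$. A set $A\subseteq\cF_x$ is \emph{closed} if it contains every $P$ with $\pi^mP\in\pi^mA$ for all $m$. By Krull's intersection theorem, ideals and their cosets are closed.

\begin{lemma}\label{lem:compact}
If $A_1\supseteq A_2\supseteq\cdots$ are non-empty closed affine subspaces of $\cF_x$, then $\pi^m\bigcap_iA_i=\bigcap_i\pi^mA_i\ne\emptyset$ for all $m$.
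\end{lemma}

\begin{proof}
For each $l$, the finite-dimensional affine spaces $\pi^lA_i$ are eventually equal to some $B_l\neq\emptyset$. Truncation maps $B_{l+1}$ onto $B_l$. So each element of $B_m$ lifts to a series $P$ with $\pi^lP\in B_l$ for all $l$, and $P$ lies in every $A_i$.
\end{proof}

\subsection{Differentiable functions}
Ideals of jets are Whitney convex. Hence the main theorem of \cite{F05}, with Whitney's classical extension theorem for finite sets, contains the following. For its interpretation by Lipschitz selections see \cite{S08}.

\begin{theorem}[Fefferman]\label{thm:Feff}
For all $m,n$ there is an integer $k(m,n)$ with the following property. Let $Z\subseteq\R^n$ and, for $y\in Z$, let $A(y)$ be a coset of an ideal of $\cP_m\cong\cF_y/\fm_y^{m+1}$. Suppose that, for some $C$, every $S\subseteq Z$ with $\#S\le k(m,n)$ admits $p_y\in A(y)$, $y\in S$, with $\|(p_y)\|_m\le C$. Then there is $F\in C^{m,1}(\R^n)$ with $J^m_yF\in A(y)$ for all $y\in Z$.
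\end{theorem}

We give $C^m(\R^n)$ the topology of $C^m$-convergence on compact sets.

\begin{theorem}[Whitney \cite{W48}; see {\cite[Chapter II]{M66}}]\label{thm:spectral}
A function $F\in C^m(\R^n)$ lies in the closure of an ideal $\cJ\subseteq C^m(\R^n)$ if and only if $J^m_xF\in J^m_x\cJ$ for every $x$.
\end{theorem}

\subsection{Ordinal codimension}\label{ssec:ordinal}
For an ideal $I\subseteq\cF_x$ let $h_I(t):=\dim\cF_x/(I+\fm_x^{t+1})$. Take $x=0$ and let $\fa\subseteq\R[z]$ be generated by the lowest order forms of the elements of $I$. Then $h_I$ is the Hilbert function of the graded ring $(\R[z]/\fa)[z_0]$, whose defining ideal is saturated. Macaulay's growth theorem and Gotzmann's regularity theorem \cite[Sections 4.2 and 4.3]{BH} give:
\begin{enumerate}
\item[(H1)] There is a unique sequence $n\ge a_1\ge\cdots\ge a_s\ge0$, of length $s=s(I)\ge0$, such that $h_I(t)$ agrees for large $t$ with
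\[
p_I(t):=\sum_{i=1}^s\binom{t+a_i-i+1}{a_i}.
\]
If $I$ is proper, then $a_1$ is the Krull dimension of $\cF_x/I$.
\item[(H2)] $h_I(t)=p_I(t)$ for all $t\ge s(I)$.
\item[(H3)] If an ideal $K$ satisfies $h_K(t)\le p_I(t)$ for one $t\ge\max\{s(I),1\}$, then it does so for all larger $t$.
\end{enumerate}
We define ordinals $o(I)$ and $r(I)$, and $c(I)\in\N$, by
\[
o(I):=\om^{a_1}+\cdots+\om^{a_s}=\om\cdot r(I)+c(I).
\]
So $c(I)$ counts the $a_i$ that vanish, and $r(I)$ records the others. Comparing the sequences $(a_i)$ at their first difference, we see that $o(K)<o(I)$ if and only if $p_K(t)<p_I(t)$ for large $t$. Consequently:
\begin{enumerate}
\item[(O1)] If $I\subsetneq K$, then $o(K)<o(I)$, and hence $r(K)\le r(I)$.
\item[(O2)] If $r(K)=r(I)$, then $p_I-p_K=c(I)-c(K)=s(I)-s(K)$.
\item[(O3)] If $n\ge2$ and $I\not\subseteq\fm_x^{m+1}$, then $r(I)\le\om^{n-2}m$.
\end{enumerate}
For (O3), note that a principal ideal whose generator has order $j$ has $s=j$ and $a_1=\cdots=a_j=n-1$.

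\subsection{Borel classes}
The class $\mathbf\Sigma^0_1$ consists of the open sets, and $\mathbf\Pi^0_\al$ of the complements of the sets in $\mathbf\Sigma^0_\al$. For $\al>1$, $\mathbf\Sigma^0_\al$ consists of the countable unions of sets from $\bigcup_{1\le\be<\al}\mathbf\Pi^0_\be$. A non-meager Borel subset of a Polish space is comeager in some non-empty open set. See \cite{K95}.

\section{Smooth selections}\label{sec:selection}

In this section, $H$ is a bundle and $I(x)$ is the ideal of which $H(x)$ is a coset (any ideal, if $H(x)$ is empty). Then $I$ is itself a bundle.

\subsection{Selections of finite order}
A \emph{$C^m$-selection} of $H$ on an open set $U$ is a function $F\in C^m(U)$ with $J^m_yF\in\pi^mH(y)$ for all $y\in U$. It is also a $C^l$-selection for $l\le m$. The $C^m$-selections of $I$ form an ideal of $C^m(U)$, and those of $H$, if there are any, form a coset of this ideal.

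\begin{lemma}\label{lem:local}
A series $P\in\cF_x$ lies in $H'(x)$ if and only if, for every $m$, there is a $C^m$-selection $F$ of $H$ near $x$ with $J^m_xF=\pi^mP$.
\end{lemma}

\begin{proof}
If $P\in H'(x)$, apply Theorem~\ref{thm:Feff} on $Q(x,\de)$ with $A(x)=\{\pi^mP\}$ and $A(y)=\pi^mH(y)$ for $y\ne x$. Conversely, the condition implies $P\in H(x)$, as $H(x)$ is closed. By Taylor's theorem, the $m$-jets of a $C^{m+1}$-selection have uniformly bounded norm $\|\cdot\|_m$ on the finite subsets of a small cube around $x$.
\end{proof}

The following facts follow from Lemma~\ref{lem:local} by induction on $\al$. We use them without further comment.
\begin{itemize}
\item $I^\al(x)$ is an ideal, and $H^\al(x)$ is empty or a coset of $I^\al(x)$.
\item Refinement is local: for open $U$, $H^\al|_U$ depends only on $H|_U$. In particular, if $H^{\be+1}=H^\be$ on $U$, then $H^\al=H^\be$ on $U$ for all $\al\ge\be$.
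\item A smooth selection of $H$ on an open set is a smooth selection of every $H^\al$ there.
\item Refinement commutes with affine changes of coordinates.
\end{itemize}

\begin{lemma}\label{lem:dense}
Suppose that $H'$ has no empty value, and let $l\ge m$. Then $H$ has a $C^l$-selection on $\R^n$. Moreover, every $C^m$-selection $F$ of $H'$ on $\R^n$ is a limit in $C^m(\R^n)$ of $C^l$-selections of $H$.
\end{lemma}

\begin{proof}
Gluing the local selections of Lemma~\ref{lem:local} by a partition of unity gives a $C^l$-selection $G$ of $H$. Let $\cJ\subseteq C^m(\R^n)$ be the ideal generated by the $C^l$-selections of $I$. For each $x$, Lemma~\ref{lem:local} provides a $C^l$-selection $G_x$ of $H$ near $x$ with $J^m_xG_x=J^m_xF$. Multiplying $G_x-G$ by a cutoff function, we find $J^m_x(F-G)\in J^m_x\cJ$.

By Theorem~\ref{thm:spectral}, $F-G$ is a limit of finite sums $\sum\varphi_iG_i$, where $\varphi_i\in C^m(\R^n)$ and the $G_i$ are $C^l$-selections of $I$. After a further approximation the $\varphi_i$ are smooth. Then $G+\sum\varphi_iG_i$ is a $C^l$-selection of $H$.
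\end{proof}

\begin{remark}\label{rem:first}
Conversely, if $H$ has $C^l$-selections for all $l$, then $H'$ has no empty value. Indeed, apply Lemma~\ref{lem:compact} to the sets $A_l$ of all $P\in\cF_x$ such that $\pi^lP$ is the jet of a $C^l$-selection of $H$ near $x$.
\end{remark}

\begin{proposition}\label{prop:stable}
If $H'=H$ and $H$ has no empty value, then every $P\in H(x)$ is the Taylor series at $x$ of a smooth selection of $H$.
\end{proposition}

\begin{proof}
Replacing $H(x)$ by $\{P\}$ preserves the hypotheses, by Lemma~\ref{lem:local}. So it suffices to find one smooth selection. By Lemma~\ref{lem:dense}, there are $C^m$-selections $F_m$ of $H$ with $\|F_{m+1}-F_m\|_{C^m(Q(m+1))}\le2^{-m}$. For each $m$, the sequence $(F_l)_{l\ge m}$ converges in $C^m(\R^n)$. The limit $F$ is smooth and is a $C^m$-selection for all $m$. Since $H(y)$ is closed, $T_yF\in H(y)$ for all $y$.
\end{proof}

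\subsection{Ordinal codimension under refinement}
Fix a point, which we take to be the origin, and let $J:=I'(0)$. Let $\fa\subseteq\R[z]$ be the ideal of lowest order forms of $J$, and let $\operatorname{in}(\fa)$ be its initial ideal for the graded reverse lexicographic order. Put
\[
\De:=\{\be\in\N^n:z^\be\notin\operatorname{in}(\fa)\}.
\]
The monomials $z^\be$ with $\be\in\De$, $|\be|\le t$, form a basis of $\cF_0/(J+\fm_0^{t+1})$. Let $\R[\De]$ be the span of all $z^\be$, $\be\in\De$. Since $\De$ is closed under lowering coordinates, $\R[\De]$ is also spanned by the $(z-y)^\be$, $\be\in\De$, for any $y$.

\begin{lemma}\label{lem:span}
Let $N\ge1$ and $t\ge0$. If $y_1,\ldots,y_N$ are distinct and close enough to $0$, then Taylor expansion maps $\R[\De]$ onto
\[
B:=\bigoplus_{i=1}^NB_i,\qquad B_i:=\cF_{y_i}/(I(y_i)+\fm_{y_i}^{t+1}).
\]
\end{lemma}

\begin{proof}
Write $\tau G\in B$ for the Taylor expansion of a function $G$. Let $L:=N(t+1)$ and let $\cQ$ be the space of polynomials of degree less than $L$ in each variable. Let $\Pi G\in\cQ$ be the tensor product Hermite interpolant of $G$ whose nodes in the $j$-th variable are the $j$-th coordinates of $y_1,\ldots,y_N$, each repeated $t+1$ times. Then $\tau\Pi G=\tau G$. As the $y_i$ are distinct, it follows that $\tau\cQ=B$. If $G$ is $C^{nL}$ near $0$, then the Hermite--Genocchi formula for divided differences shows that
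\[
\Pi G\to\sum_{z^\mu\in\cQ}\frac{\p^\mu G(0)}{\mu!}z^\mu\qquad\text{as }y_1,\ldots,y_N\to0.
\]

For each monomial $z^\mu\in\cQ$ choose $R_\mu\in\R[\De]$ with $z^\mu-R_\mu\in J+\fm_0^{nL+1}$. By Lemma~\ref{lem:local}, there is a $C^{nL}$-selection $G_\mu$ of $I$ near $0$ with $J^{nL}_0(R_\mu+G_\mu)=z^\mu$. Then $\Pi(R_\mu+G_\mu)\to z^\mu$. So these polynomials span $\cQ$ when the $y_i$ are close to $0$. Their images under $\tau$ are the $\tau R_\mu$, because $\tau G_\mu=0$.
\end{proof}

For $N=1$ and fixed $t$, the lemma gives $h_{I(y)}(t)\le h_J(t)$ for $y$ near $0$. Taking $t=s(J)+1$ and using (H2) and (H3), we obtain
\begin{equation}\label{eq:usc}
o(I(y))\le o(J)\qquad\text{for all $y$ near $0$.}
\end{equation}
Using many points at once gives more.

\begin{proposition}\label{prop:key}
Each $x\in\R^n$ has an open neighborhood $U$ such that, for all $y\in U\setminus\{x\}$ and all ideals $K\supsetneq I(y)$, we have $r(K)<r(I'(x))$.
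\end{proposition}

\begin{proof}
Let $x=0$, $J=I'(0)$, $s=s(J)$, and $c=c(J)$. Suppose that there are distinct points $y_i\to0$ and ideals $K_i\supsetneq I_i:=I(y_i)$ with $r(K_i)\ge r(J)$. By \eqref{eq:usc} and (O1), we may assume that
\[
\om\cdot r(J)\le o(K_i)<o(I_i)\le\om\cdot r(J)+c.
\]
By (O2), $s(K_i)<s(I_i)\le s$. So (O2) and (H2) give
\begin{equation}\label{eq:hilb}
h_J(t)-c\le h_{K_i}(t)<h_{I_i}(t)\qquad\text{for all }t\ge s.
\end{equation}
In particular, there exists $g_i\in K_i\setminus(I_i+\fm_{y_i}^{s+1})$.

Choose linear coordinates such that $z_n$ separates the points $y_i$ and lies in no associated prime of $\fa$ other than $(z_1,\ldots,z_n)$. This excludes only countably many proper subspaces of linear forms. Then $(\fa:z_n^\infty)/\fa$ is finite-dimensional. Define $\De$ in these coordinates, and let
\[
\De_+:=\{\be\in\De:\be+le_n\in\De\text{ for all }l\in\N\}.
\]
For the reverse lexicographic order, $\operatorname{in}(\fa:z_n^\infty)=\operatorname{in}(\fa):z_n^\infty$; see \cite[Proposition 15.12]{E95}. Therefore $\De\setminus\De_+$ is finite. The set $\De_+$ is closed under lowering coordinates and under adding $e_n$.

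Let $N:=\#(\De\setminus\De_+)+1$ and $t:=s+c$. Apply Lemma~\ref{lem:span} to $N$ of the points $y_i$ that are close enough to $0$. The image $W$ of $\R[\De_+]$ in $B$ has codimension less than $N$, and it is invariant under multiplication by $z_n$. The $B_i$ are the generalized eigenspaces of this operator, so $W=\bigoplus_i(W\cap B_i)$. Hence $B_i\subseteq W$ for some $i$.

Fix this $i$ and put $y:=y_i$. Let $V$ be the span of the $(z-y)^\be$ with $\be\in\De_+$ and $|\be|\le t$. Then $\dim V\le h_J(t)$, and $V$ maps onto $B_i$. Choose $R\in V$ with $R-g_i\in I_i+\fm_y^{t+1}$. Then $R\in K_i+\fm_y^{t+1}$, and $R$ has order at most $s$ at $y$. The polynomials
\[
\pi^t\big((z_n-z_n(y))^lR\big),\qquad l=0,\ldots,c,
\]
truncated at $y$, lie in $V$. They are nonzero and have distinct orders, so they are linearly independent. They all belong to the kernel of the surjection $V\to\cF_y/(K_i+\fm_y^{t+1})$. Thus $h_{K_i}(t)\le h_J(t)-c-1$, contradicting \eqref{eq:hilb}.
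\end{proof}

We can now carry out the induction on the codimension.

\begin{proposition}\label{prop:stop}
Let $\rh$ be an ordinal. If $r(I^{2\rh+2}(x))\le\rh$, then $I^\be(x)=I^{2\rh+2}(x)$ for all $\be\ge2\rh+2$.
\end{proposition}

\begin{proof}
We use induction on $\rh$ and put $\al:=2\rh$. Proposition~\ref{prop:key}, applied to the bundle $I^{\al+1}$, gives a neighborhood $U$ of $x$. Suppose that $I^\al(y)\supsetneq I^{\al+1}(y)$ for some $y\in U\setminus\{x\}$. Then
\[
\rh':=r(I^\al(y))<r(I^{\al+2}(x))\le\rh.
\]
Since $2\rh'+2\le\al$, (O1) gives $r(I^{2\rh'+2}(y))\le\rh'$. The induction hypothesis yields $I^\al(y)=I^{\al+1}(y)$, a contradiction.

So $I^{\al+1}=I^\al$ on $U\setminus\{x\}$, and by locality $I^{\al+2}=I^{\al+1}$ there. Let $P\in I^{\al+1}(x)$. For each $m$ there is a $C^m$-selection of $I^\al$ near $x$ whose jet at $x$ is $\pi^mP$. Near $x$, it is also a $C^m$-selection of $I^{\al+1}$. Hence $P\in I^{\al+2}(x)$. Thus $I^{\al+2}=I^{\al+1}$ on all of $U$, and the assertion follows by locality.
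\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}
Put $\Omega:=\om^{n-1}$. Smooth selections of $H$ are smooth selections of $H^\Omega$, so (1) implies (2). Assume (2). By Proposition~\ref{prop:stable}, it suffices to show that $(H^\Omega)'=H^\Omega$.

Fix $m$. Let $\rh:=\om^{n-2}m$ and $\be:=2\rh+2$, so that $\be+1<\Omega$. For each $y$ we have $\pi^mI^\Omega(y)=\pi^mI^\be(y)$. Indeed, if $I^\be(y)\subseteq\fm_y^{m+1}$, then both sides vanish. Otherwise $r(I^\be(y))\le\rh$ by (O3), and Proposition~\ref{prop:stop} applies. Since $\emptyset\ne H^\Omega(y)\subseteq H^\be(y)$, it follows that
\[
\pi^mH^\Omega(y)=\pi^mH^\be(y)\qquad\text{for all }y.
\]
So $H^\Omega$ and $H^\be$ have the same $C^m$-selections. If $P\in H^\Omega(x)\subseteq H^{\be+1}(x)$, then $\pi^mP$ is the jet of such a selection near $x$. As $m$ was arbitrary, $P\in(H^\Omega)'(x)$. \qed

\subsection{Proof of Theorem~\ref{thm:C}}
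Let $I$ be defined like $H$, with all $b_i=0$. Its values are ideals, by the product rule, so $H$ is a bundle on $\R^{n+M}$. If $F$ is a smooth solution of \eqref{eq:system}, then $\sum_j\xi_jF_j(x)$ is a smooth selection of $H$, and hence of $H^{\om^n}$. If $\Phi$ is a smooth selection of $H$, then $\nabla_\xi\Phi(\cdot,0)$ is a smooth solution.

The products $\xi_i\xi_j$ are smooth selections of $I$. So every value of every $I^\be$ is the unit ideal or contains $(\xi_1,\ldots,\xi_M)^2$. The quotient by the latter ideal has Krull dimension $n$, whence $\rh:=r((\xi_1,\ldots,\xi_M)^2)<\om^n$. By Proposition~\ref{prop:stop}, $I^{\be+1}=I^\be$ for $\be:=2\rh+2<\om^n$. If $H^{\om^n}$ has no empty value, then $H^{\be+1}=H^\be$, and Proposition~\ref{prop:stable} gives a smooth selection. \qed

\section{$C^\infty$ extension of functions}\label{sec:extension}

From now on $n\ge2$. We first construct sets on which the refinement is slow.

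\subsection{Sets that impose a constraint late}
Let $d:=n-1$ and write $z=(u,v)\in\R\times\R^d$. We identify $\ga\in\N^d$ with the ordinal $\om^{d-1}\ga_1+\cdots+\om\ga_{d-1}+\ga_d$. Then $\N^d$ becomes the set of ordinals below $\om^{n-1}$, and $<$ is the lexicographic order.

For $\ga\ne0$ let $i$ be the last index with $\ga_i>0$, and put
\[
\ga[m]:=\begin{cases}\ga-e_i+me_{i+1}&\text{if }i<d,\\ \ga-e_d&\text{if }i=d.\end{cases}
\]
Then $\ga[m]\le\ga[m+1]<\ga$, and
\begin{equation}\label{eq:cofinal}
\be<\ga\text{ and }|\be|<m\quad\text{imply}\quad\be\le\ga[m].
\end{equation}

For compact $X$, let $I_X$ be the bundle $H_f$ of the zero function on $X$. For every $\al$, the ideal $I_X^\al(y)$ is the unit ideal if $y\notin X$. It contains $T_yG$ whenever $G$ is smooth near $y$ and vanishes on $X$ near $y$. We call a $C^m$-function \emph{$(m,\ep)$-small} if it is supported in $Q(\ep)$ and has $C^m$-norm at most $\ep$.

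\begin{proposition}\label{prop:late}
Let $\ga\in\N^d$, $m\ge1$, $\ep>0$, and let $\cB$ be a finite set of multi-indices $\be>\ga$. There is a countable compact set $X$ in the interior of $Q(\ep)$ with the following properties.
\begin{enumerate}
\item[(a)] If $F\in C^\infty(\R^n)$ vanishes on $X$, then $\p_v^\be F(0)=0$ for all $\be\le\ga$ with $|\be|<m$.
\item[(b)] For each $\be\in\cB$ there is an $(m,\ep)$-small $C^\infty$-function $g_\be$ with $g_\be=v^\be$ on $X$.
\item[(c)] If $\ga\ne0$, there is an $(m,\ep)$-small function $g$ such that $v^\ga-g$ is a $C^m$-selection of $I_X^{\ga[m]}$.
\end{enumerate}
\end{proposition}

Thus, for large $m$, the set $X$ forces the coefficient of $v^\ga$ to vanish, but $\ga[m]$ refinements do not detect this.

\begin{proof}
We use induction on $\ga$. For $\ga=0$ take $X=\{0\}$ and $g_\be=0$. Let $\ga\ne0$ and $\ga':=\ga[m]$.

\begin{claim}\label{claim:weights}
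There is a vector $\ka$ of $d$ positive integers such that $\ka\cdot(\ga-\ga')>m$, and $\ka\cdot(\be-\ga)>m$ for all $\be>\ga'$ with $\be\ne\ga$.
\end{claim}

It suffices to make these numbers positive and then to multiply $\ka$ by $m+1$. Let $i$ be the last index with $\ga_i>0$. Put $\ka_l:=2$ for $l>i$, $\ka_i:=2m+1$, and $\ka_l:=1+\sum_{l'>l}\ka_{l'}\ga_{l'}$ for $l=i-1,\ldots,1$. Then $\ka\cdot(\ga-\ga')$ is positive, and it equals $1$ if $i<d$.

Let $l$ be the first index at which $\be$ and $\ga'$ differ. If $l<i$, then $\ka\cdot\be>\ka\cdot\ga$ by the choice of $\ka_l$. If $l=i$, then $\be-\ga\in\N^d\setminus\{0\}$. If $l>i$, then $\be-\ga'-e_l\in\N^d$, so $\ka\cdot\be\ge\ka\cdot\ga'+2>\ka\cdot\ga$. This proves Claim~\ref{claim:weights}.

\medskip

Let $\Ga(t):=(t,t^{\ka_1},\ldots,t^{\ka_d})$. Let $0<\de<\min\{1,\ep\}/2$, to be chosen small. For $j\ge1$ put $t_j:=4^{-j}\de$, $s_j:=t_j/2$, and $\ep_j:=s_j/10$. Apply the induction hypothesis to $\ga'$, $m+j$, $\ep_j$, and $\cB\cup\{\ga\}$, and translate the result by $(s_j,0)$. This does not change the monomials $v^\be$. We obtain sets $X_j$, smooth functions $g_{\be,j}$, and, if $\ga'\ne0$, functions $g_j$. Define
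\[
X:=\{0\}\cup\{\Ga(t_j):j\ge1\}\cup\bigcup_{j\ge1}X_j\subseteq Q(\de).
\]
This set is countable and compact. The cubes $Q((s_j,0),\ep_j)$ are disjoint and miss the points $\Ga(t_j)$. For $\be\in\cB\cup\{\ga\}$, the series
\[
S_\be:=\sum_jg_{\be,j}
\]
converges in every $C^l$-norm. So $S_\be$ is smooth and flat at $0$, and $\|S_\be\|_{C^m}\le\de$. It equals $v^\be$ on each $X_j$ and vanishes near each $\Ga(t_j)$.

Let $\chi(z):=\chi_0(z/\de)$, where $\chi_0$ is smooth, equal to $1$ on $Q(1)$, and supported in $Q(2)$. The constants implied by $O(\de)$ below do not depend on $\de$.

(a) Let $F$ be smooth and vanish on $X$. For $\be\le\ga'$, the function $u\mapsto\p_v^\be F(u,0)$ vanishes at $s_j$ for all large $j$, so it is flat at $0$. Hence $T_0F$ involves only monomials $u^av^\be$ with $\be>\ga'$. By Claim~\ref{claim:weights}, the coefficient of $t^{\ka\cdot\ga}$ in the Taylor series of $F\circ\Ga$ is $\p_v^\ga F(0)/\ga!$. But $F\circ\Ga$ vanishes at all $t_j$, so it is flat at $0$. Together with \eqref{eq:cofinal}, this gives (a).

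(b) For $\be\in\cB$ put
\[
g_\be:=S_\be+\chi\,u^{\ka\cdot(\be-\ga)}(v^\ga-S_\ga).
\]
This smooth function equals $v^\be$ at $0$, on the $X_j$, and at the $\Ga(t_j)$. It is supported in $Q(2\de)$. Since $\ka\cdot(\be-\ga)>m$, its $C^m$-norm is $O(\de)$.

(c) Let $a:=\ka\cdot(\ga-\ga')>m$. The polynomial $P:=v^\ga-u^av^{\ga'}$ vanishes along $\Ga$.

\begin{claim}\label{claim:center}
$P\in I_X^\al(0)$ for all $\al\le\ga'$.
\end{claim}

We use induction on $\al$. The case $\al=0$ and the limit steps are clear. Suppose that $P\in I_X^\al(0)$ and $\al<\ga'$. Given $l$, choose $j_0$ with $m+j_0\ge l$ and $\ga'[m+j_0]\ge\al$. The function
\[
G:=(v^\ga-S_\ga)-u^a\Big(v^{\ga'}-\sum_{j\ge j_0}g_j\Big)
\]
is of class $C^l$, and $J^l_0G=\pi^lP\in\pi^lI_X^\al(0)$. Near $\Ga(t_j)$ it equals $P$, so it is smooth and vanishes on $X$ there. Near a point of $X_j$, $j\ge j_0$, the first bracket is smooth and vanishes on $X$. The second bracket equals $v^{\ga'}-g_j$ there, which is a $C^l$-selection of $I_{X_j}^\al$, and hence of $I_X^\al$ by locality. So $G$ is a $C^l$-selection of $I_X^\al$ near $0$. By Lemma~\ref{lem:local}, $P\in I_X^{\al+1}(0)$. This proves Claim~\ref{claim:center}.

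\medskip

Let $\varphi(u):=\sum_j\varphi_0(u/t_j)$, where $\varphi_0$ is smooth, supported in $[0.9,1.1]$, and $\varphi_0(1)=1$. Then $\varphi(u)=0$ on the $X_j$, $\varphi(t_j)=1$, and $|\varphi^{(l)}(u)|\le C_l|u|^{-l}$. Put
\[
g:=S_\ga+\chi\,\varphi(u)\,u^av^{\ga'}.
\]
Since $a>m$, this function is of class $C^m$, with $J^m_0g=0$ and $\|g\|_{C^m}=O(\de)$. It is supported in $Q(2\de)$. The function $v^\ga-g$ vanishes on $X$ and is smooth near $X\setminus\{0\}$. Its $m$-jet at $0$ is $\pi^mP$. By Claim~\ref{claim:center}, it is a $C^m$-selection of $I_X^{\ga'}$.

For small $\de$, the finitely many functions $g_\be$ and $g$ are $(m,\ep)$-small.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}
The equivalence is Theorem~\ref{thm:B} for $H_f$.

For the optimality, fix $0<\ga<\om^{n-1}$. For $j\ge1$, apply Proposition~\ref{prop:late} to $\ga$, $m=j$, $\ep=2^{-j}/10$, and $\cB=\emptyset$, and translate by $(2^{-j},0)$. We obtain sets $X_j$ and functions $g_j$ in disjoint cubes. On $X_\ga:=\{0\}\cup\bigcup_jX_j$ define a continuous function by
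\[
f(0):=0,\qquad f:=(-1)^jv^\ga\quad\text{on }X_j.
\]
By (a), a smooth extension $F$ would satisfy $\p_v^\ga F(2^{-j},0)=(-1)^j\ga!$ for all large $j$. This is impossible.

Near each point $y\ne0$, the function $f$ has a smooth extension, so $H_f^\ga(y)\ne\emptyset$. We show by induction that $0\in H_f^\al(0)$ for $\al\le\ga$. Only the successor step needs an argument. Suppose that $0\in H_f^\al(0)$ and $\al<\ga$. Given $l$, choose $j_0\ge l$ with $\ga[j_0]\ge\al$. For $y\in X_j$ we have
\[
H_f^\al(y)=(-1)^jT_y(v^\ga)+I_{X_j}^\al(y).
\]
By (c), $\sum_{j\ge j_0}(-1)^jg_j$ is therefore a $C^l$-selection of $H_f^\al$ near $0$. Its $l$-jet at $0$ vanishes. Hence $0\in H_f^{\al+1}(0)$.

Finally, place rescaled copies of the countably many sets $X_\ga$ in disjoint cubes that converge to a point outside all of them. Let $X$ be their union together with that point. Extend each of the functions above by zero. By locality, $X$ has the required property. \qed

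\subsection{Proof of Theorem~\ref{thm:D}}
Fix a cube $Q$ that contains $X$ in its interior. All norms are now taken over $Q$. Since $H_f^\al$ imposes no condition outside $X$, we may regard selections as functions on $Q$. Let $\cC:=C^\infty(Q)$, a separable Fr\'echet space, and $Y:=\cC|_X=C^\infty(\R^n)|_X$. The set $\cD$ of polynomials with rational coefficients is dense in $\cC$ and in each $C^l(Q)$. By Lemma~\ref{lem:local} and induction, $aH_f^\al+bH_g^\al\subseteq H_{af+bg}^\al$ for $a,b\in\R$.

\subsubsection*{The upper bound}
Let $B(0,m,R)$ be the closure in $C(X)$ of the set of all $G|_X$ with $G\in\cC$ and $\|G\|_{C^m}<R$. For $0<\al<\om^{n-1}$ put
\[
B(\al,m,R):=\bigcap_{\be<\al}\ \bigcap_{l\ge1}\ \bigcup_{G\in\cD,\ \|G\|_{C^m}<R}\big(G|_X+B(\be,l,1/l)\big).
\]
By induction on $\al$, this set is of class $\mathbf\Pi^0_{2\al+1}$, and it contains $G|_X$ for every $G\in\cC$ with $\|G\|_{C^m}<R$.

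\begin{claim}\label{claim:upper}
If $f\in B(\al,m+1,R)$, then $H_f^\al$ has a $C^m$-selection of $C^m$-norm at most $R$.
\end{claim}

For $\al=0$ this follows from the Arzel\`a--Ascoli theorem. For $\al>0$ choose $\be_1\le\be_2\le\cdots<\al$ with $\sup_l(\be_l+1)=\al$. For $l>m$, the definition and the induction hypothesis give a $C^l$-selection $F_l$ of $H_f^{\be_l}$ with $\|F_l\|_{C^{m+1}}\le R+1/l$. A subsequence converges in $C^m(Q)$ to some $F$ with $\|F\|_{C^m}\le R$.

Fix $x\in X$. Let $A_l$ be the set of $P\in\cF_x$ such that $\pi^lP$ is the jet at $x$ of a local $C^l$-selection of $H_f^{\be_l}$. These are decreasing non-empty closed affine spaces, and $J^m_xF\in\pi^mA_l$ for all $l>m$. By Lemma~\ref{lem:local}, $\bigcap_lA_l\subseteq H_f^\al(x)$. Lemma~\ref{lem:compact} now yields $J^m_xF\in\pi^mH_f^\al(x)$, which proves Claim~\ref{claim:upper}.

\medskip

If no $H_f^\al$ with $\al<\om^{n-1}$ has an empty value, then neither has $H_f^{\om^{n-1}}$, by Lemma~\ref{lem:compact}. So Claim~\ref{claim:upper} and Theorem~\ref{thm:A} give
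\[
Y=\bigcap_{\al<\om^{n-1}}\ \bigcup_{R=1}^\infty B(\al,1,R).
\]
The union is of class $\mathbf\Sigma^0_{2\al+2}$, and $2\al+2<\om^{n-1}$. Hence $Y$ is of class $\mathbf\Pi^0_{\om^{n-1}}$.

\subsubsection*{The lower bound}
We use Vaught transforms, as in the theory of Polishable subgroups \cite{FS06}. Let $Y_\al$ be the vector space of all $f\in C(X)$ such that $H_f^\al$ has no empty value. We give $Y_0=C(X)$ its usual topology. For $\al>0$, we topologize $Y_\al$ by the seminorms
\[
\|f\|_{\be,m}:=\inf\{\|F\|_{C^m}:F\text{ is a $C^m$-selection of }H_f^\be\},\qquad\be<\al,\ m\in\N.
\]
They are finite by Lemma~\ref{lem:dense}, and they increase with $\be$ and $m$. If $F$ is a $C^l$-selection of $H_f^\be$ and $G\in\cC$, then
\begin{equation}\label{eq:approx}
\|f-G|_X\|_{\be,l}\le\|F-G\|_{C^l}.
\end{equation}
Thus $Y$ is dense in each $Y_\al$.

\begin{claim}\label{claim:closure}
Let $\be<\al$, $f\in Y_\al$, and $\|f\|_{\be,m}<\ep$. Then $f$ lies in the closure in $Y_\be$ of $\{G|_X:G\in\cC,\ \|G\|_{C^m}<\ep\}$.
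\end{claim}

Let $F$ be a $C^m$-selection of $H_f^\be$ with $\|F\|_{C^m}<\ep$. If $\be=0$, approximate $F$ by polynomials. Otherwise let $\be'<\be$ and $l\ge m$. Since $F$ is a $C^m$-selection of $H_f^{\be'+1}$, Lemma~\ref{lem:dense} gives a $C^l$-selection of $H_f^{\be'}$ of $C^m$-norm less than $\ep$. Approximate it in $C^l(Q)$ by polynomials and use \eqref{eq:approx}. This proves Claim~\ref{claim:closure}.

\medskip

For a Borel set $A\subseteq C(X)$ and a non-empty open set $V\subseteq\cC$, let $A^V$ be the set of $f\in C(X)$ for which $\{G\in V:f+G|_X\in A\}$ is not meager.

\begin{claim}\label{claim:vaught}
If $A$ is of class $\mathbf\Sigma^0_{1+\al}$, then $A^V\cap Y_\al$ is open in $Y_\al$.
\end{claim}

If $\al=0$, then $A^V=\bigcup_{G\in V}(A-G|_X)$ is open. Let $\al>0$ and $f\in A^V\cap Y_\al$. The set $A$ is a countable union of sets of class $\mathbf\Pi^0_{1+\be}$ with $\be<\al$. For one of them, say $D$, there is a non-empty open $W\subseteq V$ such that $f+G|_X\in D$ for comeager many $G\in W$. Choose a non-empty open set $W'$ and a ball $O=\{G\in\cC:\|G\|_{C^m}<\ep\}$ with $W'+O\subseteq W$.

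Let $Z$ be the set of $g\in C(X)$ such that $g+G|_X\in D$ for comeager many $G\in W'$. Then $f+O|_X\subseteq Z\subseteq A^V$. As $Z$ is the complement of $(C(X)\setminus D)^{W'}$, the induction hypothesis shows that $Z\cap Y_\be$ is closed in $Y_\be$. By Claim~\ref{claim:closure}, $Z$ contains $f+g$ for all $g\in Y_\al$ with $\|g\|_{\be,m}<\ep$. This proves Claim~\ref{claim:vaught}.

\medskip

Suppose that $Y$ is of class $\mathbf\Pi^0_{1+\al}$. Its complement $A$ satisfies $A^{\cC}=A$. By Claim~\ref{claim:vaught}, $Y_\al\setminus Y$ is open in $Y_\al$. Since $Y$ is dense, $Y_\al=Y$. For the set $X$ of Theorem~\ref{thm:A}, this fails for every $\al<\om^{n-1}$. \qed

\end{document}
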